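# Diophantine exponents of Mahler numbers: rationality and Becker's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a Mahler function of arbitrary order with rational coefficients, and let $b$ be an integer with $|b|\ge2$. We prove that if $f(1/b)$ is irrational, then its irrationality exponent is rational. Badziahin proved this for homogeneous equations of order one. The result answers a question of Adamczewski and Rivoal, and shows that the spectrum of irrationality exponents of Mahler numbers is $\mathbb Q\cap[2,\infty)$. We prove the same rationality for linear forms and for simultaneous approximation in every dimension. We also prove that every transcendental value of a Mahler function at an algebraic point is an $S$-number, which contains Becker's conjecture on automatic numbers.

## 1. Introduction

Let $d\ge2$. A series $f\in\overline{\mathbb Q}((x))$ is a *$d$-Mahler function* if the series $f(x^{d^j})$, $j\ge0$, span a finite-dimensional $\overline{\mathbb Q}(x)$-vector space. Equivalently, $f$ satisfies a nontrivial equation $\sum_j P_j(x)f(x^{d^j})=Q(x)$ with polynomial coefficients. These functions form a ring. Each has its coefficients in a number field and is meromorphic in the unit disc (see [BCR], [AF26]).

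A *Mahler number* is a value $f(1/b)$, where $f\in\mathbb Q((x))$ is a Mahler function, $b\in\mathbb Z$, $|b|\ge2$, and $1/b$ is not a pole. (The paper [Ba] uses the variable $1/x$.) Every automatic real number is a Mahler number.

Let $1,\xi_1,\dots,\xi_s$ be real numbers, linearly independent over $\mathbb Q$. Define $w(\xi_1,\dots,\xi_s)$ and $\lambda(\xi_1,\dots,\xi_s)$ as the suprema of the $w$ and $\lambda$ for which, respectively,
$$|p_0+p_1\xi_1+\dots+p_s\xi_s|\le(\max|p_i|)^{-w},\qquad \max_i|q\xi_i-p_i|\le |q|^{-\lambda}$$
have infinitely many integer solutions. The irrationality exponent is $\mu(\xi)=1+w(\xi)$. We write $w_s(\xi)$ and $\lambda_s(\xi)$ for the exponents of $(\xi,\dots,\xi^s)$. A transcendental number is an *$S$-number* if $w_s(\xi)=O(s)$. This last definition also applies to complex $\xi$.

### Previous results

Bugeaud [Bu] showed that every rational number $\ge2$ is the irrationality exponent of an automatic number. Adamczewski and Rivoal [AR] asked whether the irrationality exponent of an automatic number is always rational. Bell, Bugeaud and Coons [BBC] proved that $\mu$ is finite for Mahler numbers.

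Badziahin [Ba] proved that $\mu$ is rational when $f(x)=\frac{A(x)}{B(x)}f(x^d)$, provided that $AB$ does not vanish on the orbit of the evaluation point. He also expressed $\mu$ through the continued fraction of $f$. Rajchert [Ra] extended this formula and method to inhomogeneous equations of order one. I know of no general rationality theorem in higher order or higher dimension.

Becker conjectured that irrational automatic numbers are $S$-numbers. Conjecture 5.1 of [AF26] predicts the same for all transcendental values of Mahler functions at algebraic points. Galochkin [Ga] proved this in order one. Adamczewski and Bugeaud [AB] showed that irrational automatic numbers are $S$- or $T$-numbers. The best general bound is due to Adamczewski and Faverjon [AF26]. It is $w_s(f(\alpha))=O(s^\tau)$, where $\tau$ is the transcendence degree over $\overline{\mathbb Q}(x)$ of the field generated by all the $f(x^{d^j})$.

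### New results

**Theorem 1.** *Let $f_1,\dots,f_s\in\mathbb Q((x))$ be $d$-Mahler functions. Let $b$ be an integer with $|b|\ge2$ such that $1/b$ is not a pole of any $f_i$, and put $\xi_i=f_i(1/b)$. If $1,\xi_1,\dots,\xi_s$ are linearly independent over $\mathbb Q$, then $w(\xi_1,\dots,\xi_s)$ and $\lambda(\xi_1,\dots,\xi_s)$ are rational numbers.*

There is no assumption on the order of the equations or on their singularities. Taking $f_i=f^i$ and using [Bu] gives the following corollary, which settles Problems 1 and 2 of [Ba].

**Corollary 2.** *The set of irrationality exponents of irrational Mahler numbers is $\mathbb Q\cap[2,\infty)$, and so is the set of irrationality exponents of irrational automatic numbers. If $\xi$ is a transcendental Mahler number, then $w_s(\xi)$ and $\lambda_s(\xi)$ are rational for every $s\ge1$.*

The next theorem proves Becker's conjecture and Conjecture 5.1 of [AF26]. We write $\mathcal M(\beta)$ for the Mahler measure of an algebraic number $\beta$.

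**Theorem 3.** *Let $f\in\overline{\mathbb Q}((x))$ be a Mahler function. Let $\alpha$ be algebraic, with $0<|\alpha|<1$, and not a pole of $f$. There is a constant $C$ such that, for every $s\ge1$,*
$$|f(\alpha)-\beta|\ge\mathcal M(\beta)^{-Cs}$$
*for all but finitely many algebraic $\beta$ of degree $s$. In particular, $f(\alpha)$ is algebraic or an $S$-number.*

The proofs give no algorithm for computing the exponents or $C$.

### Method and quoted results

We write $\xi=a_nF(\alpha^{d^n})$, where $F$ solves a Mahler system, and construct Padé-type approximations in which the vector $a_n$ is a parameter. Auxiliary functions of this kind, counted with a Hilbert function, appear in Adamczewski and Faverjon's proof of Nishioka's theorem [AF23]. They are analogous to the graded Padé approximants of Chudnovsky [Ch], used by Fischler and Rivoal [FR] for $E$-functions. The main new ingredients are a zero lemma (§3) and a canonical height with rational values that governs the successive minima (§§4–6).

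Besides textbook facts, we use three results.

**(DML)** (Ghioca–Xie [GX, Theorem 1.2].) *Let $A\in GL_m(\mathbb C(x))$ be defined and invertible at $\gamma^{d^n}$ for all $n\ge0$. Let $a_n\in\mathbb C^m$ be row vectors with $a_{n+1}=a_nA(\gamma^{d^n})$. For every polynomial $P$, the set $\{n:P(\gamma^{d^n},a_n)=0\}$ is eventually periodic.*

**(FC)** (Formal classification of $q$-difference systems; see [PR], [RSZ].) *Let $q>1$ and $C\in GL_m(\mathbb C((t)))$. There are $e\ge1$ and $G\in GL_m(\mathbb C((t^{1/e})))$ such that $G(t)^{-1}C(t)G(qt)$ is block diagonal with blocks $t^{\lambda_i}C_i$. Here the $\lambda_i\in\frac1e\mathbb Z$ are distinct and the $C_i$ are constant invertible matrices.*

For the third, put $\boldsymbol\xi=(1,\xi_1,\dots,\xi_s)$. For nonzero $p\in\mathbb Q^{s+1}$, let $p^*$ be a primitive integer vector proportional to $p$, and set
$$L(p,Q)=\max\{\log|p^*|,\ Q+\log|p^*\cdot\boldsymbol\xi|\}\qquad(Q\ge0).$$
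Let $L_i(Q)$ be the least number such that $i$ independent vectors satisfy $L(p,Q)\le L_i(Q)$. The functions $L_1\le\dots\le L_{s+1}$ are nonnegative, nondecreasing and $1$-Lipschitz. By Minkowski's second theorem, their sum is $Q+O(1)$.

**(PG)** (Schmidt–Summerer [SS]; see Roy [Ro, §3].) *Put $\psi_j=\liminf_{Q\to\infty}(L_1(Q)+\dots+L_j(Q))/Q$. Then $w=1/\psi_1-1$ and $\lambda=1/\psi_s-1$.*

The order, or valuation, of a vector always means the minimum over its entries.

## 2. The field of an orbit

Let $K\subset\mathbb C$ be a number field and let $f_1,\dots,f_s\in K((x))$ be nonzero $d$-Mahler functions. Let $\alpha\in K$, with $0<|\alpha|<1$, be a pole of none of them. Fix the numbers $\xi_i=f_i(\alpha)$.

**Lemma 4.** *After replacing $\alpha$ and $d$ by suitable powers of themselves, and writing $x_n=\alpha^{d^n}$, we can find $A\in GL_m(K(x))$, columns $F_i\in K((x))^m$ and rows $a_n\in K^m$ such that:*

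1. *$F_i(x)=A(x)F_i(x^d)$, and on $0<|x|\le|\alpha|$ the $F_i$ converge and $A^{\pm1}$ have no poles;*
2. *$a_{n+1}=a_nA(x_n)$ and $\xi_i=a_nF_i(x_n)$ for all $n\ge 0$;*
3. *if $P\in K(x)[Y_1,\dots,Y_m]$ vanishes at $(x_n,a_n)$ for infinitely many $n$, then it does so for all large $n$.*

*Proof.* Consider one function $f=f_i$. Let the entries of $F$ be a basis of the $K(x)$-span of the $f(x^{d^j})$. The entries of $F(x^d)$ are again independent, as one sees by splitting a relation with polynomial coefficients according to exponents modulo $d$. Hence $F(x)=A(x)F(x^d)$ with $A$ invertible.

Take $n$ so large that $F$ converges and $A^{\pm1}$ have no poles on $0<|x|\le2|\alpha|^{d^n}$. We have $f(x)=\rho(x)F(x^{d^n})$ for a row $\rho$ of rational functions. To handle a possible pole of $\rho$ at $\alpha$ we use derivatives (compare [AF17]). Put $x=\alpha e^t$ and take the constant term in $t$. This expresses $f(\alpha)$ as a $K$-linear combination of the entries of $(\partial^jF)(\alpha^{d^n})$, $0\le j\le J$, for some $J$, where $\partial=x\,\mathrm d/\mathrm dx$.

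The column $(F,\partial F,\dots,\partial^JF)$ satisfies a block triangular Mahler system with diagonal blocks $d^jA$. Neither its matrix nor the inverse has a pole in the punctured disc above. Use the same $n$ for all the $f_i$, take the direct sum of these systems, pad the columns with zeros, and replace $\alpha$ by $\alpha^{d^n}$. This gives (1) and (2).

For an arithmetic progression $\mathcal P$, let $I_{\mathcal P}\subset K(x)[Y_1,\dots,Y_m]$ be the ideal of polynomials vanishing at $(x_n,a_n)$ for all large $n\in\mathcal P$. By Noetherianity, choose $\mathcal P=i+r\mathbb N$ with $I_{\mathcal P}$ maximal among these ideals. Suppose $P$ vanishes for infinitely many $n\in\mathcal P$. By (DML), $P\in I_{\mathcal P'}$ for a progression $\mathcal P'\subset\mathcal P$, and maximality gives $I_{\mathcal P'}=I_{\mathcal P}$. So (3) holds once we replace $\alpha,a_0,d,A$ by $x_i$, $a_i$, $d^r$ and $A(x)A(x^d)\cdots A(x^{d^{r-1}})$. ∎

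Let $\mathcal S$ be the ring of complex sequences, two sequences being identified if they agree for large $n$. Write $\rho[n]$ for the $n$th term of $\rho$. The shift $(\sigma\rho)[n]=\rho[n+1]$ is an automorphism of $\mathcal S$.

Identify a convergent Laurent series $h(x)$ with the sequence $(h(x_n))$. Let $y=(y_1,\dots,y_m)\in\mathcal S^m$ be the sequence $(a_n)$, and put $R=K(x)[y]\subset\mathcal S$. Then
$$\sigma x=x^d,\qquad \sigma y=yA(x).$$
By Lemma 4(3), nonzero elements of $R$ are invertible in $\mathcal S$. Thus $R$ has a fraction field $\mathbb L\subset\mathcal S$, consisting of $K$-valued sequences, and:

**(G)** *An element of $\mathbb L$ with infinitely many zero terms is zero.*

Let $R_M$ be the $K(x)$-span of the monomials in $y$ of degree at most $M$, and let $\phi(M)=\dim R_M$. The Hilbert function $\phi$ is eventually a nonzero polynomial, so
$$\phi(M+D)/\phi(M)\to1\qquad(M\to\infty,\ D\text{ fixed}).\tag{2.1}$$
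Fix monomials $e_1,e_2,\dots$ such that, for each $M$, the first $\phi(M)$ have degree at most $M$ and form a basis of $R_M$.

Put $\widehat R=R\otimes_{K(x)}K((x))$ and $\widehat R_M=R_M\otimes_{K(x)}K((x))$. For $G=\sum G_i(x)e_i\in\widehat R$, put $\operatorname{ord}G=\min_i\operatorname{ord}_0G_i$. Extend $\sigma$ to $\widehat R$ by $h(x)\mapsto h(x^d)$. Since $y=(\sigma y)A^{-1}$, the set $\sigma(R_M)$ spans $R_M$. Hence $\sigma$ acts on coordinate vectors in $\widehat R_M$ by
$$W(x)\longmapsto B(x)W(x^d),\qquad B\in GL_{\phi(M)}(K(x)).\tag{2.2}$$

For elements of $\widehat R$ with convergent coordinates, $G[n]=\sum G_i(x_n)e_i[n]$ defines a ring homomorphism to $\mathcal S$. The elements $g_i=yF_i(x)\in\widehat R_1$ satisfy
$$\sigma g_i=g_i,\qquad g_i[n]=\xi_i.$$

Put $\ell_n=-\log|x_n|=d^n\ell_0$. For a tuple $a$ of algebraic numbers, let $h(a)$ be the absolute logarithmic Weil height of $(1:a)$. Since $h(a_{n+1})\le h(a_n)+O(d^n)$, there is $c\ge1$ with
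$$h(x_n),\ h(a_n),\ \log^+|a_n|\ \le\ c\ell_n.\tag{2.3}$$
Therefore, for fixed $G\in\widehat R_M$ with convergent coordinates,
$$\log|G[n]|\le(cM-\operatorname{ord}G)\ell_n+O(1).\tag{2.4}$$

## 3. Proof of Theorem 3

We may assume $f\ne0$. Apply §2 to the single function $f$, and write $\xi=\xi_1$ and $g=g_1$. Put
$$\kappa=[K:\mathbb Q],\qquad r=\lceil8c\kappa\rceil,\qquad J=r\kappa.$$
Now fix a degree $s\ge1$ and put $D=rs$. The numbers $d,\kappa,r,J$ do not depend on $s$.

**The auxiliary polynomial.** By (2.1), choose $M$ with $(D+1)\phi(M)>D\phi(M+D)$. Consider polynomials
$$P(Y)=\sum_{j=0}^D\sum_{i=1}^{\phi(M)}P_{ij}(x)e_iY^j\in R[Y],\qquad P_{ij}\in K[x],\quad\deg P_{ij}\le N.$$
They form a $K$-space of dimension $(D+1)\phi(M)(N+1)$. The element $P(g)$ lies in $\widehat R_{M+D}$, and its order is bounded below independently of $N$. So the condition $\operatorname{ord}P(g)\ge DN$ consists of at most $\phi(M+D)(DN+O(1))$ linear equations.

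Fix $N>c(M+D)$ so large that there is a nonzero solution $P$. Put $X_n=N\ell_n$, and let $p_n\in K[Y]$ be the $n$th term of $P$. By (2.3) and (2.4), for large $n$,
$$h(p_n)\le2cX_n,\qquad\log|p_n(\xi)|\le-(D-1)X_n,\tag{3.1}$$
where $h(p_n)$ is the height of the tuple of coefficients.

**Zero lemma.** *There is $n_1$ such that only finitely many algebraic numbers of degree $s$ are common roots of $p_n,p_{n+1},\dots,p_{n+J}$ for some $n\ge n_1$.*

*Proof.* Factor $P=\rho\prod_iQ_i$, with $\rho\in\mathbb L^*$ and the $Q_i\in\mathbb L[Y]$ monic and irreducible. Choose $n_1$ so that, for $n\ge n_1$, we have $\rho[n]\ne0$ and $p_n=\rho[n]\prod Q_i[n]$, with $Q_i[n]\in K[Y]$ monic of degree $\deg Q_i$.

If $\beta$ has degree $s$ and $Q_i[n](\beta)=0$, then $\deg Q_i\ge[K(\beta):K]\ge s/\kappa$. At most $D\kappa/s=J$ factors have such a degree. By the pigeonhole principle, each $\beta$ in the statement is therefore a common root of $Q_i[n]$ and $Q_i[n+j]$ for some $i$, some $1\le j\le J$ and some $n\ge n_1$.

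Suppose there are infinitely many such $\beta$. Then infinitely many of them share the same pair $(i,j)$, and they involve infinitely many $n$. The resultant of $Q_i$ and $\sigma^jQ_i$ has infinitely many zero terms, so it is zero by (G). Both polynomials are monic of the same degree and $Q_i$ is irreducible, so $\sigma^jQ_i=Q_i$. The sequence $Q_i[n]$ is then eventually periodic, and its members have only finitely many roots in total. This is a contradiction. ∎

**Conclusion.** Let $\beta$ have degree $s$, with $|\xi-\beta|\le1$. By Northcott's theorem we may assume that $\log\mathcal M(\beta)=sh(\beta)$ is large. Let $n_0$ be least with $X_{n_0}\ge4\kappa\log\mathcal M(\beta)$. Apart from finitely many $\beta$, the zero lemma gives $n\in[n_0,n_0+J]$ with $p_n(\beta)\ne0$.

Liouville's inequality and $2c\kappa s\le D/4$ give
$$\log|p_n(\beta)|\ge-\kappa s\bigl(h(p_n)+Dh(\beta)+\log(D+1)\bigr)\ge-\tfrac12DX_n-O(1).$$
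Since $D\ge8$, (3.1) shows that $|p_n(\xi)|\le\frac12|p_n(\beta)|$. The coefficients of $p_n$ have modulus at most $e^{\kappa h(p_n)}\le e^{DX_n/4}$. Hence
$$\tfrac12|p_n(\beta)|\le|p_n(\beta)-p_n(\xi)|\ll e^{DX_n/4}|\xi-\beta|.$$
The implied constants do not depend on $\beta$. For large $\mathcal M(\beta)$ we obtain
$$\log|\xi-\beta|\ge-DX_n\ge-4\kappa r\,d^{J+1}s\log\mathcal M(\beta).$$
This is the required inequality, with $C=4\kappa rd^{J+1}$.

It follows that Koksma's exponents satisfy $w_s^*(\xi)=O(s)$. If $\xi$ is transcendental, it is therefore an $S^*$-number, and hence an $S$-number by Koksma's theorem [Ko]. ∎

## 4. Rationality of degree growth

**Lemma 5.** *Let $B\in GL_m(\mathbb C((x)))$ and put $\sigma W=B(x)W(x^d)$. For nonzero $W\in\mathbb C((x))^m$, the limit*
$$\nu(W)=\lim_{k\to\infty}d^{-k}\operatorname{ord}(\sigma^kW)$$
*exists and is rational. Moreover, $|\nu(W)-\operatorname{ord}W|$ is bounded in terms of $B$.*

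*Proof.* The quantity $|\operatorname{ord}\sigma W-d\operatorname{ord}W|$ is bounded in terms of $B$. Telescoping gives the limit and the bound. With $\nu(0)=\infty$, we have
$$\nu(W+W')\ge\min\{\nu(W),\nu(W')\},\qquad\nu(hW)=\operatorname{ord}h+\nu(W),\qquad\nu(\sigma W)=d\nu(W).$$
Take a nontrivial relation $\sum_ih_i\sigma^iW=0$ over $\mathbb C((x))$. Two of its nonzero terms must have the same value of $\nu$. So $\operatorname{ord}h_i+d^i\nu(W)=\operatorname{ord}h_j+d^j\nu(W)$ for some $i\ne j$, and $\nu(W)\in\mathbb Q$. ∎

For nonzero $W\in\mathbb C(x)^m$, put $\deg W=-\sum_{\gamma\in\mathbb P^1(\mathbb C)}\operatorname{ord}_\gamma W$. This is the maximal degree of the entries once $W$ is scaled to have coprime polynomial entries. The next result extends to arbitrary systems the analysis of cancellations in [Ba], which treats diagonal $2\times2$ matrices.

**Proposition 6.** *Let $B\in GL_m(\mathbb C(x))$, let $W_0\in\mathbb C(x)^m$ be nonzero, and put $W_{k+1}(x)=B(x)W_k(x^d)$. Then $\lim d^{-k}\deg W_k$ exists and is rational.*

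*Proof.* Put $\varepsilon_{\gamma,k}=\operatorname{ord}_\gamma W_{k+1}-\operatorname{ord}_\gamma\bigl(W_k(x^d)\bigr)$. These integers are bounded, and they vanish unless $\gamma$ is one of the finitely many poles of $B^{\pm1}$. Since $\deg W_{k+1}=d\deg W_k-\sum_\gamma\varepsilon_{\gamma,k}$, the limit exists and equals
$$\deg W_0-\sum_\gamma\sum_{k\ge0}d^{-k-1}\varepsilon_{\gamma,k}.$$
For $\gamma=0$ the inner sum telescopes to $\nu(W_0)-\operatorname{ord}_0W_0$, which is rational by Lemma 5. The same argument applies at $\infty$, with the variable $1/x$.

For $\gamma\in\mathbb C^*$ we have $\varepsilon_{\gamma,k}=\operatorname{ord}_\gamma W_{k+1}-\operatorname{ord}_{\gamma^d}W_k$. We claim that, for each $\gamma\in\mathbb C^*$, the sequence $\operatorname{ord}_\gamma W_k$ is eventually affine in $k$ on each residue class modulo some integer. Given the claim, the bounded sequence $\varepsilon_{\gamma,k}$ is eventually periodic, and the proposition follows.

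To prove the claim, put
$$B_k(x)=B(x)B(x^d)\cdots B(x^{d^{k-1}}),\qquad\gamma_k=\gamma^{d^k},\qquad Y_k(t)=B_k(\gamma e^{t/d^k})\in GL_m(\mathbb C((t))).$$
Since $W_k=B_k(x)W_0(x^{d^k})$, we have
$$\operatorname{ord}_\gamma W_k=\operatorname{ord}_t\bigl(Y_k(t)W_0(\gamma_ke^t)\bigr),\qquad Y_{k+1}(t)=Y_k(t/d)B(\gamma_ke^{t/d}).\tag{4.1}$$

*Case 1: $\gamma$ is not a root of unity.* The $\gamma_k$ are distinct. So for $k\ge k_0$, say, $B^{\pm1}$ and $W_0$ are regular at $\gamma_k$, and $W_0(\gamma_k)\ne0$. Choose $J$ such that $t^JY_{k_0}^{\pm1}$ have entries in $\mathbb C[[t]]$. By (4.1) the same holds for all $k\ge k_0$, and so $|\operatorname{ord}_\gamma W_k|\le J$.

Let $Z_k$ be the vector of coefficients of $t^JY_k$ modulo $t^{2J+1}$. By (4.1), $Z_{k+1}=Z_k\widetilde B(\gamma_k)$ for a fixed matrix $\widetilde B$ of rational functions, which is defined and invertible at these $\gamma_k$. For $j\le2J$, the coefficient of $t^j$ in $t^JY_k(t)W_0(\gamma_ke^t)$ is linear in $Z_k$, with coefficients that are fixed rational functions of $\gamma_k$. By (DML), its vanishing is an eventually periodic condition on $k$. Hence $\operatorname{ord}_\gamma W_k$ is eventually periodic.

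*Case 2: $\gamma$ is a root of unity.* Choose $r\ge1$ with $\gamma_{k+r}=\gamma_k$ for all large $k$, and fix such a $k$. Put $q=d^r$ and $C(t)=B_r(\gamma_ke^t)$. Then
$$W_{k+rj}(\gamma e^{t/d^k})=Y_k(t)\,C(t)C(qt)\cdots C(q^{j-1}t)\,W_0(\gamma_ke^{q^jt}).$$
Apply (FC), and decompose $G(t)^{-1}W_0(\gamma_ke^t)=\sum_iV_i(t)$ according to the blocks. The right-hand side becomes
$$\sum_it^{j\lambda_i}q^{\lambda_ij(j-1)/2}\,U_{i,j}(t),\qquad U_{i,j}(t)=Y_k(t)G(t)\,C_i^jV_i(q^jt).$$

If $V_i\ne0$, then $\operatorname{ord}_tU_{i,j}$ is bounded in $j$, because $Y_kG$ is a fixed invertible matrix and $C_i$ is constant and invertible. Among these $i$, take the one with least $\lambda_i$. For large $j$, the order of the sum is $j\lambda_i+\operatorname{ord}_tU_{i,j}$. Each coefficient of each entry of $U_{i,j}$ is a linear recurrence sequence in $j$. By the Skolem–Mahler–Lech theorem, the bounded sequence $\operatorname{ord}_tU_{i,j}$ is eventually periodic. This proves the claim. ∎

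## 5. A canonical height for subspaces

We return to the setting of §2 and put $\mathbf g=(1,g_1,\dots,g_s)$. For $p\in R^{s+1}$ and $t\ge0$, define
$$\|p\|_t=\max\{-\operatorname{ord}p,\ t-\operatorname{ord}(p\cdot\mathbf g)\}.$$
Let $\Gamma_M\subset R_M^{s+1}$ be the set of vectors whose entries are $K[1/x]$-linear combinations of $e_1,\dots,e_{\phi(M)}$. The symbol $C_M$ denotes constants that depend only on $M$ and the data of §2.

**Proposition 7.** *One can attach a real number $H_t(S)$ to every nonzero subspace $S\subset\mathbb L^{s+1}$ and every $t\ge0$, so that:*

- **(a)** *$t\mapsto H_t(S)$ is the maximum of at most two affine functions with rational coefficients, and $H_t(\mathbb L^{s+1})=t$;*
- **(b)** *$H_{dt}(\mathbb L\,\sigma(S))=dH_t(S)$;*
- **(c)** *$H_t(S+S')\le H_t(S)+H_t(S')$ if $S\cap S'=0$;*
- **(d)** *$H_t(\mathbb Lp)\le\|p\|_t+C_M$ for nonzero $p\in\Gamma_M$.*

*Proof.* **Step 1: $\widehat R$ is a domain.** Let $\mathbb L_0$ be the algebraic closure of $K(x)$ in $\mathbb L$. It is a finite extension $K(x)(\theta)$. Let $\Phi(x,Y)$ be the minimal polynomial of $\theta$. The extension $\mathbb L/\mathbb L_0$ is regular, so it suffices to show that $\mathbb L_0\otimes_{K(x)}K((x))$ is a field.

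Elements of $\mathbb L$ are $K$-valued sequences. If one of them is algebraic over $K$, its minimal polynomial therefore has a root in $K$. Thus $K$ is algebraically closed in $\mathbb L$, and $\Phi$ is irreducible over $\mathbb C(x)$.

By (2.2), $\sigma$ preserves linear independence over $K(x)$ in $R$, and hence in $\mathbb L$. So $\sigma\theta$ has the same degree as $\theta$. It therefore generates $\mathbb L_0$, with minimal polynomial $\Phi(x^d,Y)$.

Consequently $\Phi(x,Y)$ and $\Phi(x^d,Y)$ define the same cover of the $x$-line. Its finite set of branch points in $\mathbb C^*$ equals its own preimage under $x\mapsto x^d$, so it is empty by counting. A connected finite unramified cover of $\mathbb C^*$ is totally ramified over $0$. Hence $\Phi$ is irreducible over $\mathbb C((x))$, as required.

**Step 2: a function field in one variable.** Let $e$ be the transcendence degree of $\mathbb L/K(x)$. Let $u$ be an $m\times e$ matrix of indeterminates, and put
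$$\mathbb E=\mathbb L(u),\qquad z=yu\in\mathbb E^e,\qquad K'=K(u,z),\qquad\mathbb E_0=K'(x).$$
The entries of $z$ are $e$ generic linear combinations of the generators $y_i$, so they form a transcendence basis of $\mathbb E/K(x,u)$. Thus $x$ and the entries of $u$ and $z$ are algebraically independent over $K$, and $\Delta=[\mathbb E:\mathbb E_0]$ is finite.

Extend $\sigma$ to $\mathbb E$ by $\sigma u=A(x)^{-1}u$. Then $\sigma z=z$ and $\sigma\mathbb E_0\subset\mathbb E_0$. Since $\mathbb E=\mathbb E_0[y]=\mathbb E_0[\sigma y]$, the image under $\sigma$ of a basis of $\mathbb E/\mathbb E_0$ spans $\mathbb E$, and so is again a basis. It follows that $\sigma$ commutes with the norm from $\mathbb E$ to $\mathbb E_0$.

Let $v$ run over the places of $\mathbb E/K'$. Normalize $v$ to extend the order function of the place $v_0$ of $K'(x)$ below it, and put $n_v=[\mathbb E_v:(\mathbb E_0)_{v_0}]\deg(v_0)/\Delta$. Write $v\mid0$ if $v$ lies over $x=0$. Then $\sum_{v\mid0}n_v=1$. For a nonzero vector $\omega$ over $\mathbb E$, put
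$$h_{\mathbb E}(\omega)=-\sum_vn_vv(\omega).$$
By the product formula, this is invariant under scaling.

**Step 3: the limit $\hat h(\omega)=\lim d^{-k}h_{\mathbb E}(\sigma^k\omega)$ exists and is rational.** Take new indeterminates $Z_i$, fixed by $\sigma$, and form the norm $N_{\mathbb E/\mathbb E_0}(\sum\omega_iZ_i)$. Multiply it by an element of $\mathbb E_0^*$ so that its coefficients as a polynomial in $Z$ become coprime elements of $K(x)[u,z]$. The result $\chi_\omega\in K(x)[u,z,Z]$ is unique up to $K(x)^*$. Let $W_\omega$ be the vector of all its coefficients in $K(x)$.

Scale $\chi_\omega$ so that the entries of $W_\omega$ are coprime in $K[x]$. Its $Z$-coefficients are then coprime in $K[x,u,z]$, and hence in $K'[x]$. So their height over $K'(x)$ is $\deg_x\chi_\omega=\deg W_\omega$. By Gauss's lemma at each place, the height of the norm form is also $\Delta h_{\mathbb E}(\omega)$. Thus
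$$\Delta\,h_{\mathbb E}(\omega)=\deg W_\omega.$$

On $K(x)[u,z]$, the map $\sigma$ is an embedding of the coefficient field followed by an invertible linear change of variables. It therefore preserves coprimality. Since it also commutes with the norm, we may take $\chi_{\sigma^k\omega}=\sigma^k\chi_\omega$. On polynomials in $u,z,Z$ of bounded total degree, $\sigma$ acts on coefficient vectors by $W\mapsto B(x)W(x^d)$, with $B$ invertible. Proposition 6 now gives the assertion.

**Step 4: the places over $0$.** Let $v\mid0$. The completion $\mathbb E_v$ contains $K'((x))$, so there is a natural homomorphism $\widehat R[u]\to\mathbb E_v$. We show that it is injective.

By Step 1, $\widehat R[u]$ is a domain, and it is algebraic over its subring $K((x))[u,z]$. Every nonzero element therefore divides a nonzero polynomial expression in $u,z$ with coefficients in $K((x))$. Such an expression has nonzero image in $K'((x))$, as one sees by expanding in powers of $x$. This proves injectivity.

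Consequently $v$ defines a norm on the finite-dimensional $K((x))$-space $\widehat R_M$. Since $K((x))$ is complete, all such norms are equivalent, and $|v-\operatorname{ord}|\le C_M$ on $\widehat R_M\setminus\{0\}$. By (2.2) and Lemma 5, for nonzero $G\in\widehat R_M$ and every $v\mid0$,
$$\nu(G):=\lim_kd^{-k}\operatorname{ord}\sigma^kG=\lim_kd^{-k}v(\sigma^kG)\in\mathbb Q,\qquad|\nu(G)-\operatorname{ord}G|\le C_M.\tag{5.1}$$
The second expression shows that $\nu$ is a valuation on $\widehat R$. It satisfies $\nu(\sigma G)=d\nu(G)$.

Combining this with Step 3, for every nonzero vector $\omega$ over $R$ we get
$$\eta(\omega):=-\lim_kd^{-k}\sum_{v\nmid0}n_vv(\sigma^k\omega)=\hat h(\omega)+\nu(\omega)\in\mathbb Q.\tag{5.2}$$

**Step 5: the height.** Let $\dim S=j$. Choose a generator $\omega$ of $\bigwedge^jS$ with coordinates in $R$. Let $\iota\omega\in\bigwedge^{j-1}\widehat R^{s+1}$ be its contraction with the linear form $p\mapsto p\cdot\mathbf g$. Define
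$$H_t(S)=\eta(\omega)+\max\{-\nu(\omega),\ t-\nu(\iota\omega)\},$$
with $\nu(0)=\infty$. Multiplying $\omega$ by a nonzero $\rho\in R$ adds $\nu(\rho)$ to each of $\eta(\omega)$, $\nu(\omega)$ and $\nu(\iota\omega)$. So $H_t(S)$ is well defined.

The first part of (a) follows from (5.1) and (5.2). For the whole space, take $\omega$ with single coordinate $1$. Then $\eta(\omega)=\nu(\omega)=0$, and $\nu(\iota\omega)=\nu(\mathbf g)=0$ because $\sigma\mathbf g=\mathbf g\ne0$.

Property (b) holds because $\sigma$ commutes with $\iota$ and multiplies $\eta$ and $\nu$ by $d$.

Property (c) follows from the ultrametric inequalities
$$\eta(\omega\wedge\omega')\le\eta(\omega)+\eta(\omega'),\qquad\nu(\omega\wedge\omega')\ge\nu(\omega)+\nu(\omega'),$$
and the identity $\iota(\omega\wedge\omega')=\iota\omega\wedge\omega'\pm\omega\wedge\iota\omega'$.

For (d), let $p\in\Gamma_M$ be nonzero. If $v\nmid0$, then $v(1/x)\ge0$, so $v(\sigma^kp)\ge M\,v(\sigma^k(1,y))$. Hence $\eta(p)\le M\eta((1,y))$, and (d) follows from (5.1). ∎

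Let $\mathbb L^\infty=\bigcup_k\sigma^{-k}\mathbb L\subset\mathcal S$. This is a field satisfying (G). A nonzero subspace $S\subset(\mathbb L^\infty)^{s+1}$ has a basis defined over $\sigma^{-k}\mathbb L$ for all large $k$. Put
$$H_t(S)=d^{-k}H_{d^kt}\bigl(\sigma^k(S)\cap\mathbb L^{s+1}\bigr).$$
By (b), this does not depend on $k$. Properties (a) and (c) remain valid over $\mathbb L^\infty$.

## 6. Proof of Theorem 1

Apply §2 with $K=\mathbb Q$ and $\alpha=1/b$. Then every $1/x_n$ is an integer.

**Lemma 8.** *For all $M\ge0$ and $T\ge0$, there are $\mathbb L$-independent vectors $p_1,\dots,p_{s+1}\in\Gamma_M$ and integers $\tau_1\le\dots\le\tau_{s+1}$ such that*
$$\|p_i\|_T\le\tau_i,\qquad\sum_i\tau_i\le\frac{\phi(M+1)}{\phi(M)}(T+C_M).$$

*Proof.* For integers $N\ge-1$, let $\Gamma(N)=\{p\in\Gamma_M:\|p\|_T\le N\}$. This is a finite-dimensional $\mathbb Q$-space, and $\Gamma(-1)=0$. Let $r(N)$ be the dimension of its $\mathbb L$-span. Let $\tau_i$ be the least $N$ with $r(N)\ge i$, and choose independent $p_i\in\Gamma(\tau_i)$.

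Vectors $q_j\in\Gamma(N)$ that are $\mathbb Q$-independent modulo $\Gamma(N-1)$ are independent over $\mathbb Q(x)$. Otherwise there is a relation $\sum c_j(x)q_j=0$ with $c_j\in\mathbb Q[x]$ and not all $c_j(0)$ zero. It gives
$$\sum c_j(0)q_j=-\sum\bigl(c_j(x)-c_j(0)\bigr)q_j\in\Gamma(N-1),$$
a contradiction.

The $\mathbb L$-span of $\Gamma(N)$ projects injectively onto some $r(N)$ coordinates. Its intersection with $R_M^{s+1}$ therefore has $\mathbb Q(x)$-dimension at most $r(N)\phi(M)$. Thus $\dim\Gamma(N)-\dim\Gamma(N-1)\le r(N)\phi(M)$. Summing, for $N\ge\tau_{s+1}$,
$$\dim\Gamma(N)\le\phi(M)\sum_i(N+1-\tau_i).$$

On the other hand, the $p\in\Gamma_M$ with $\operatorname{ord}p\ge-N$ form a space of dimension $(s+1)\phi(M)(N+1)$. For such $p$, the element $p\cdot\mathbf g\in\widehat R_{M+1}$ has order at least $-N-C_M$. Requiring order at least $T-N$ imposes at most $\phi(M+1)(T+C_M+1)$ linear conditions. Hence
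$$\dim\Gamma(N)\ge(s+1)\phi(M)(N+1)-\phi(M+1)(T+C_M+1).$$
Comparing the two bounds proves the lemma. ∎

**Lemma 9.** *For every $t>0$, the limits $\Lambda_i(t)=\lim_nL_i(t\ell_n)/\ell_n$ exist. For every $\varepsilon>0$ there is a basis $q_1,\dots,q_{s+1}$ of $(\mathbb L^\infty)^{s+1}$ such that, for all $i$ and all large $n$,*
$$L(q_i[n],t\ell_n)\le(\Lambda_i(t)+\varepsilon)\ell_n,\qquad H_t(\mathbb L^\infty q_i)\le\Lambda_i(t)+\varepsilon.\tag{6.1}$$

*Proof.* Let $D_n\le e^{c\ell_n}$ be the least common denominator of $a_n$. Fix a nonzero $p\in\Gamma_M$. Since $1/x_n\in\mathbb Z$, the vectors $D_n^Mp[n]$ have a common denominator independent of $n$. Apply (2.4) to the entries of $p$ and to $p\cdot\mathbf g$. For large $n$ this gives
$$L(p[n],T\ell_n)\le(\|p\|_T+C_M)\ell_n.\tag{6.2}$$
Take $C_M$ large enough for both (6.2) and Proposition 7(d).

By (2.1), choose $M$ with $t\phi(M+1)/\phi(M)<t+\varepsilon$. Apply Lemma 8 with $T=d^kt$, and put
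$$q_i=\sigma^{-k}p_i,\qquad\theta_i=d^{-k}(\tau_i+C_M).$$
Fix $k$ so large that $\sum\theta_i\le t+\varepsilon$. Since $T\ell_{n-k}=t\ell_n$, we have, for large $n$,
$$L(q_i[n],t\ell_n)\le\theta_i\ell_n,\qquad H_t(\mathbb L^\infty q_i)\le\theta_i.$$

By (G), applied to their determinant, the vectors $q_i[n]$ are independent for large $n$. Hence $L_i(t\ell_n)\le\theta_i\ell_n$ for every $i$. As $\sum_iL_i(t\ell_n)=t\ell_n+O(1)$, it follows that
$$(\theta_i-\varepsilon)\ell_n-O(1)\le L_i(t\ell_n)\le\theta_i\ell_n.$$
The upper and lower limits of $L_i(t\ell_n)/\ell_n$ thus differ by at most $\varepsilon$, for every $\varepsilon>0$. So the limit exists, and $\theta_i\le\Lambda_i(t)+\varepsilon$. ∎

The functions $\Lambda_i$ are nonnegative, nondecreasing and $1$-Lipschitz. By equicontinuity, the convergence is uniform on compact subsets of $(0,\infty)$. Also $\Lambda_i(dt)=d\Lambda_i(t)$. Put $\Sigma_j=\Lambda_1+\dots+\Lambda_j$, so that $\Sigma_0=0$ and $\Sigma_{s+1}(t)=t$. Then
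$$\psi_j=\min_{1\le t\le d}\frac{\Sigma_j(t)}t=\min_{t>0}\frac{\Sigma_j(t)}t.\tag{6.3}$$

**Lemma 10.** *If $1\le j\le s$ and $\Lambda_j(t_0)<\Lambda_{j+1}(t_0)$, then there is a subspace $S\subset(\mathbb L^\infty)^{s+1}$ with $\Sigma_j(t)=H_t(S)$ for all $t$ near $t_0$.*

*Proof.* Choose $0<\delta<t_0$ with $\Lambda_j(t_0)+3\delta<\Lambda_{j+1}(t_0)$. For large $n$, the rational vectors $p$ with
$$L(p,t_0\ell_n)\le(\Lambda_j(t_0)+3\delta)\ell_n$$
span a space $S_n$ of dimension exactly $j$.

Let $|t-t_0|\le\delta$ and $0<\varepsilon\le\delta$, and take a basis as in (6.1). For $i\le j$ and large $n$, the Lipschitz bounds give
$$L(q_i[n],t_0\ell_n)\le(\Lambda_i(t)+\varepsilon+\delta)\ell_n\le(\Lambda_j(t_0)+3\delta)\ell_n.$$
So $q_1[n],\dots,q_j[n]$ span $S_n$.

It follows that the $\mathbb L^\infty$-span $S$ of $q_1,\dots,q_j$ does not depend on $t$, $\varepsilon$ or the basis. Indeed, for two such families taken together, all minors of size $j+1$ vanish for large $n$.

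By Proposition 7(a), (c) and (6.1),
$$H_t(S)\le\Sigma_j(t)+j\varepsilon,\qquad t\le H_t(S)+\sum_{i>j}(\Lambda_i(t)+\varepsilon).$$
Since $\sum_{i>j}\Lambda_i(t)=t-\Sigma_j(t)$, letting $\varepsilon\to0$ gives $H_t(S)=\Sigma_j(t)$. ∎

**Each $\psi_j$ is rational.** Let $t_0$ attain the minimum in (6.3). Let $i+1,\dots,i'$ be all the indices $l$ with $\Lambda_l(t_0)=\Lambda_j(t_0)$, so that $i<j\le i'$. Put
$$\Psi=\frac{i'-j}{i'-i}\,\Sigma_i+\frac{j-i}{i'-i}\,\Sigma_{i'}.$$
Since $\Lambda_1\le\dots\le\Lambda_{s+1}$, we have $\Psi\ge\Sigma_j$ everywhere, with equality at $t_0$. Hence $\Psi(t)/t$ attains its minimum $\psi_j$ at $t_0$.

Each of $i,i'$ is either $0$, or $s+1$, or an index to which Lemma 10 applies. By Proposition 7(a), near $t_0$ the function $\Psi$ is therefore a maximum of finitely many affine functions with rational coefficients.

If $t_0$ is rational, then so is $\psi_j=\Psi(t_0)/t_0$. If $t_0$ is irrational, it is not a break point, so $\Psi(t)=at+a'$ near $t_0$ with $a,a'\in\mathbb Q$. The function $a+a'/t$ has a local minimum only when $a'=0$. Thus $\psi_j=a\in\mathbb Q$.

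**Each $\psi_j$ is positive.** We use an argument of Schmidt and Summerer [SS]. It suffices to treat $\psi_1$. Suppose $\Lambda_1(t_0)=0$, and let $j\le s$ be the largest index with $\Lambda_j(t_0)=0$. By monotonicity and $\Lambda_i(dt)=d\Lambda_i(t)$, the function $\Lambda_j$ vanishes identically, while $\Lambda_{j+1}$ is everywhere positive. Hence $L_j(Q)=o(Q)$, and $L_j(Q)<L_{j+1}(Q)$ for all large $Q$.

For large $Q$, the $j$-dimensional space spanned by the $p$ with $L(p,Q)\le L_j(Q)$ is then locally constant in $Q$, and hence constant. The form $p\cdot\boldsymbol\xi$ does not vanish on this rational subspace. Minkowski's second theorem in the subspace gives $L_1(Q)+\dots+L_j(Q)=Q+O(1)$. This contradicts $L_j(Q)=o(Q)$.

Thus $\psi_1$ and $\psi_s$ are positive rational numbers. By (PG), $w$ and $\lambda$ are rational. This proves Theorem 1. ∎
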